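\documentclass[11pt]{article}
\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\hypersetup{colorlinks=true,allcolors=blue}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eqdef}{\coloneqq}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sG}{\mathsf{s}_{\mathrm{graph}}}
\newcommand{\sH}{\mathsf{s}_{\mathrm{hyper}}}
\newcommand{\sD}{\mathsf{s}_{\mathrm{dir}}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\mincut}{mincut}
\DeclareMathOperator{\gain}{gain}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rd}{rd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

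\title{Approximate Terminal Cuts Require Exponential Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The terminal cut function of a weighted graph with $k$ terminals gives, for every
bipartition of the terminals, the value of a minimum cut separating the two parts.
Storing it exactly is known to take exponential space. A basic question in vertex
sparsification is what can be saved by allowing $(1+\epsilon)$-approximation.

We prove two lower bounds that hold for every data structure.
(i) If $\epsilon=o(k^{-1/2})$, then $2^{(1-o(1))k}$ bits are necessary, so listing all the
values is optimal up to the $o(1)$ term.
(ii) For larger $\epsilon$, down to $k^{-0.49}$, the space is at least $k^{\Omega(1/\epsilon^2)}$.
The same bounds hold for the number of edges in cut and flow sparsifiers with arbitrary
Steiner vertices. They also give a negative answer to a question of Kenneth and Krauthgamer,
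who asked whether terminal cut functions are sums of simple splitting functions.

We further show that $k^{\Omega(\log k)}$ bits are necessary in hypergraphs for a fixed
$\epsilon>0$, and in directed graphs for every constant approximation factor.
All the bounds come from one tool, a weighted hypercube in which exponentially many minimum
cuts can be adjusted independently of each other.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Many algorithms interact with a large network only through a few special vertices, called
terminals. It is then natural to replace the network by a small object that retains the cuts
between them. This idea, known as vertex sparsification, began with the mimicking networks of
Hagerup, Katajainen, Nishimura and Ragde~\cite{HKNR98} and the approximate sparsifiers of
Moitra~\cite{Moitra09}. We study how small such an object can be when its size may depend only
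on the number of terminals and on the accuracy.

Let $G=(V,E,w)$ be a graph with non-negative edge weights and a set $T\subseteq V$ of $k$
terminals. Its \emph{terminal cut function} is
\[
  \forall S\subseteq T,\qquad
  \mincut_G(S)\eqdef \min_{U\subseteq V:\ U\cap T=S}\cut_G(U),
\]
where $\cut_G(U)$ is the weight of the edges with one endpoint in $U$ and one outside it.
We use the same notation for a hypergraph, where $\cut_G(U)$ counts the hyperedges that meet
both $U$ and $V\setminus U$, and for a directed graph, where it counts the arcs leaving $U$.
A \emph{cut sparsifier of quality $q$} for $G$ is a graph $G'$ with the same terminals, and
any number of other (Steiner) vertices, such that $\mincut_G\le\mincut_{G'}\le q\cdot\mincut_G$.

The two ends of the accuracy range have been studied extensively. For $q=1$, sparsifiers of
size $2^{2^k}$ exist~\cite{HKNR98} and size $2^{\Omega(k)}$ is
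necessary~\cite{KR13,KR14,KPZ19}. For $q=O(\log k/\log\log k)$, a graph on the terminals alone
suffices~\cite{Moitra09}. Much less is known for $q=1+\epsilon$. Sparsifiers of size
$\poly(k/\epsilon)$ exist for quasi-bipartite graphs~\cite{AGK14,ADKKP16,JLLS23} and for planar
graphs~\cite{CT24}, which suggests that approximation might remove the exponential cost in all
graphs. A weaker goal is to store the values in an arbitrary data structure.

We formalize this goal as follows. A lower bound should not arise merely from the cost of
writing very large or very small numbers, so we only ask for the value
$\clip(y)\eqdef\min\{\max\{y,1/k\},k\}$. This relaxation makes our results stronger.
Throughout, $\log$ is to base $2$ and $H_2$ is the binary entropy function.

\begin{definition}[Sketch]
A \emph{$q$-sketch} for a class of $k$-terminal networks consists of an encoder, which maps
each network $G$ to a string of $s$ bits, and a decoder. For every $G$ and $S\subseteq T$, the
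decoder receives the string and $S$, and with probability at least $2/3$ outputs a number in
$[y,qy]$, where $y=\clip(\mincut_G(S))$. The two procedures may share randomness and their
running time is unlimited. The least possible $s$ is denoted by $\sG(k,q)$, $\sH(k,q)$ and
$\sD(k,q)$ for graphs, hypergraphs and directed graphs, respectively.
\end{definition}

A table of rounded values is a $(1+\epsilon)$-sketch with
$O(2^k\log(\epsilon^{-1}\log k))$ bits.

\begin{question}[Space]
\label{q:space}
How large is $\sG(k,1+\epsilon)$? Is it $\poly(k/\epsilon)$, or at least much smaller than the
table?
\end{question}

Kenneth and Krauthgamer~\cite[Appendix~C]{KK24} pointed out that this problem is open in both
directions, and proposed a route to an upper bound. They proved that every sum of submodular
\emph{splitting functions} $g:2^T\to\R_+$, where $g(\emptyset)=0$, can be sparsified to
$\poly(k/\epsilon)$ terms. Since $\mincut_G$ is submodular, it would suffice to write it as a sum
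of functions with short descriptions. They showed that ordinary hyperedges do not suffice for an
exact representation, and asked about other classes.

\begin{question}[Simple Splitting Functions~\cite{KK24}]
\label{q:simple}
Is every terminal cut function a non-negative combination of splitting functions from some fixed
class of simple functions?
\end{question}

We determine the exponent in Question~\ref{q:space} for $\epsilon=o(k^{-1/2})$, and we answer
Question~\ref{q:simple} in the negative, even when approximation is allowed.
Table~\ref{table:results} lists our bounds.

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|c|l|}
\hline
\textbf{Networks} & \textbf{Approximation} & \textbf{Bits Required} & \\
\hline
graphs & $1+k^{-3/2}$ & $\Omega(2^k/\sqrt k)$ & Theorem~\ref{thm:main}\\
graphs & $1+o(k^{-1/2})$ & $2^{(1-o(1))k}$ & Theorem~\ref{thm:main}\\
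graphs & $1+\epsilon$, for $\epsilon\ge k^{-0.49}$ & $k^{\Omega(1/\epsilon^2)}$ & Theorem~\ref{thm:tradeoff}\\
hypergraphs & $1+\epsilon$, for $\epsilon\ge k^{-1/5}$ & $k^{\Omega(\log k/\epsilon^2)}$ & Theorem~\ref{thm:hyper}\\
directed graphs & any constant & $k^{\Omega(\log k)}$ & Theorem~\ref{thm:directed}\\
\hline
\end{tabular}
\caption{Our lower bounds for sketching terminal cuts, with $\epsilon$ below a small absolute
constant. In every row, $O(2^k\log k)$ bits suffice if $\epsilon\ge1/\poly(k)$.}
\label{table:results}
\end{table}

\subsection{Graphs: An Optimal Exponent}

Our main result (proved in Section~\ref{sec:bisections}) shows that inverse-polynomial error
saves almost nothing.

\begin{theorem}[Exponential Space]
\label{thm:main}
For every $k\ge4$ and $0<\epsilon\le 1/(4\sqrt k)$,
\[
  \sG(k,1+\epsilon)\ \ge\ \Omega\Big(k^{-1}\cdot 2^{(1-H_2(2\epsilon\sqrt k))\,k}\Big).
\]
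In particular, $\sG(k,1+\epsilon)\ge 2^{(1-o(1))k}$ whenever $\epsilon=o(k^{-1/2})$.
Moreover, $\sG(k,1+k^{-3/2})=\Omega(2^k/\sqrt k)$.
\end{theorem}

The last bound is within a factor $O(\sqrt k\log k)$ of the table. To our knowledge, no
super-polynomial lower bound on the space was previously known for any $\epsilon\ge1/\poly(k)$.
The theorem follows from a structural fact: on well-separated bisections, a terminal cut function
can take arbitrary values in a window of inverse-polynomial width.

\begin{theorem}[Prescribing Minimum Cuts]
\label{thm:prescribe}
Let $k\ge4$ be even and let $0<\delta\le1/2$. Let $S_1,\dots,S_m\subseteq T$ be sets of size $k/2$
with $\delta k\le|S_i\triangle S_j|\le(1-\delta)k$ for all $i\ne j$. Then for all
$v_1,\dots,v_m\in[1-\frac{\delta}{2\sqrt k},\,1]$ there is a graph $G$ with
$\mincut_G(S_j)=v_j$ for every $j$.
\end{theorem}

For $\delta=2/k$, the theorem says that every assignment of values from $[1-k^{-3/2},1]$ to the
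$\frac12\binom{k}{k/2}$ bisections of $T$ is realized exactly by some graph.

\paragraph{Techniques.}
The Steiner vertices form a hypercube $\{0,1\}^m$, with one direction for each set $S_j$.
We arrange that a minimum cut for $S_j$ splits the hypercube along direction $j$. Scaling the
edges in that direction by a factor $c_j$ then changes this cut and none of the other $m-1$ cuts.
The difficulty is to rule out all the remaining cuts of the hypercube, simultaneously for
exponentially many $j$ and for every choice of the scalings.

We do so by deriving the weights from a smooth distribution. Write $S_j$ as a unit vector
$a_j\in\{\pm1/\sqrt k\}^k$, and map a random point $Z\in\R^k$ to the hypercube by recording
noisy signs of $\ip{a_1}{Z},\dots,\ip{a_m}{Z}$. Translating the distribution of $Z$ along $a_j$
moves probability mass across the edges of the hypercube. This motion is a flow, and the
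terminals can be attached so that they supply it exactly. The flow uses direction $l$ at rate
$\ip{a_j}{a_l}$, which is $1$ for $l=j$ and at most $1-2\delta$ in absolute value otherwise.
Hence lowering $c_j$ from $1$ to $1-2\delta$ obstructs the $j$-th flow and no other. In the
formal proof, the flow is replaced by one integration by parts.

\subsection{Graphs: Lower Accuracy}

Our second result (proved in Section~\ref{sec:tradeoff}) covers all values of $\epsilon$ below a
constant.

\begin{theorem}[Space versus Accuracy]
\label{thm:tradeoff}
There is a constant $c>0$ such that for every $k\ge4$ and $0<\epsilon\le1/2000$,
\[
  \sG(k,1+\epsilon)\ \ge\ c\cdot 2^{\,c\,\min\{k,\ \epsilon^{-2}\log(2+\epsilon^2k)\}} .
\]
\end{theorem}

Thus no polynomial in $k$ bounds the space for all fixed $\epsilon$, even if its coefficients
may depend on $\epsilon$.

\paragraph{Techniques.}
In Theorem~\ref{thm:prescribe}, each terminal depends on one coordinate of $Z$. The $k$
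contributions partly cancel, and this causes the loss of $\sqrt k$. Here each terminal depends on a
block of about $\log k$ coordinates. With $b$ blocks the loss is only $\sqrt b$, while the
dimension, and with it $\log m$, is about $b\log k$.

\subsection{Hypergraphs and Directed Graphs}

In the two other standard models we obtain super-polynomial bounds already at constant accuracy.
Both theorems are proved in Section~\ref{sec:hyper-directed}.

\begin{theorem}[Hypergraphs]
\label{thm:hyper}
For all sufficiently large $k$ and $k^{-1/5}\le\epsilon\le1/300$, we have
$\sH(k,1+\epsilon)\ge2^{\Omega(\epsilon^{-2}\log^2k)}$.
\end{theorem}

\begin{theorem}[Directed Graphs]
\label{thm:directed}
For all sufficiently large $k$ and $1\le q\le(\log k)^{1/20}$, we have
$\sD(k,q)\ge2^{\Omega(q^{-19}\log^2k)}$.
\end{theorem}

\paragraph{Techniques.}
In a graph, every terminal is either a source or a sink. In these two models a terminal can also
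be inactive, at little or no cost, so each set $S_j$ can select a small number of useful terminals
from a large pool. We show that a pool of $e^{O(\sqrt d)}$ distributions suffices to approximate
the unit shifts of a $d$-dimensional Gaussian. This allows dimension $d\approx\log^2k$.

\subsection{Sparsifiers and Splitting Functions}

A small sparsifier is in particular a small sketch, which gives the next corollary
(see Section~\ref{sec:consequences}). It places no restriction on how the sparsifier is obtained.

\begin{corollary}[Vertex Sparsifiers]
\label{cor:sparsifiers}
In the worst case, a cut sparsifier of quality $1+\epsilon$ for a $k$-terminal graph needs
$2^{(1-o(1))k}$ edges if $\epsilon=o(k^{-1/2})$, and $k^{\Omega(1/\epsilon^2)}$ edges if
$k^{-0.49}\le\epsilon\le\epsilon_0$, where $\epsilon_0>0$ is an absolute constant. For directed
graphs, every constant quality requires $k^{\Omega(\log k)}$ arcs.
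\end{corollary}

After merging parallel edges, the number of vertices is at least the square root of these bounds.
The bounds for graphs apply also to flow sparsifiers, since these are cut sparsifiers of the same
quality (see~\cite{CT24}). The following corollary answers Question~\ref{q:simple}.

\begin{corollary}[No Simple Splitting Functions]
\label{cor:simple}
Let $\mathcal G$ be a finite family of submodular splitting functions on $T$. Suppose that for every
graph $G$, some non-negative combination $F$ of members of $\mathcal G$ satisfies
$\mincut_G\le F\le(1+\epsilon)\mincut_G$. Then $\log|\mathcal G|\ge2^{(1-o(1))k}$ if
$\epsilon=o(k^{-1/2})$, and $\log|\mathcal G|\ge k^{\Omega(1/\epsilon^2)}$ if $\epsilon$ is a
sufficiently small constant.
\end{corollary}

In the first case, naming one member of $\mathcal G$ costs almost as much as writing down an
arbitrary set function.

\subsection{Related Work}

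The exponential lower bounds of~\cite{KR13,KR14,KPZ19} concern exact values. The one
in~\cite{KPZ19} uses planar graphs, where $(1+\epsilon)$-approximation is possible in nearly linear
size~\cite{CT24}. For approximate values, the closest result is that of Chen and Tan~\cite{CT24},
who proved a lower bound of $k^{\tilde\Omega(1/\epsilon)}$ for sparsifiers obtained by contraction.
Their instances are quasi-bipartite, and therefore have nearly linear sparsifiers of other kinds.
Chen, Tan and Yang~\cite{CTY26} proved lower bounds for contraction-based flow sparsifiers of size
$k^{1+o(1)}$. Lower bounds for general sketches are known when every vertex is a
terminal~\cite{ACKQWZ16,KKTY21}, and these are necessarily polynomial.

Upper bounds that are polynomial in the total capacity at the terminals, for integer capacities,
appear in~\cite{Chuzhoy12,KW12}. Our results show that this parameter cannot be replaced by $k$ at
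high accuracy. The sparsification bound of~\cite{KK24} was recently brought within a logarithmic
factor of quadratic~\cite{BCCHZ26}. By Corollary~\ref{cor:simple}, the number of terms is not the
obstacle for terminal cuts.

Our construction builds on several earlier ideas. Balcan and Harvey~\cite{BH11} planted
exponentially many independent low values in matroid rank functions, and we obtain a similar effect
with graph cuts. Hypercubes were used for lower bounds on sparsifiers without Steiner vertices
in~\cite{CLLM10}, and such sparsifiers were related to Lipschitz extension in~\cite{MM10}.
Our use of translations is modeled on the dual of an argument of Johnson, Lindenstrauss and
Schechtman~\cite{JLS86}, who averaged the derivative of a Lipschitz extension to obtain a linear
projection. Indexing many independent structures by nearly orthogonal directions is familiar from
the Ruzsa--Szemer\'edi graphs of~\cite{FLNRRS02}. The integration by parts is Stein's
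identity~\cite{Stein81}. Lemma~\ref{lem:pool} is a soft-covering argument in the style of
Wyner~\cite{Wyner75}, and its $\sqrt d$ exponent corresponds to the large biased rectangles of the
Gap-Hamming problem (see~\cite{CR12}).

\subsection{Concluding Remarks}

We do not settle Question~\ref{q:space} for graphs at a fixed $\epsilon$. There, our lower bound is
a polynomial of degree $\Omega(1/\epsilon^2)$, and we prove no upper bound better than the table.

\begin{question}
Is $\sG(k,1+\epsilon)\le k^{\poly(1/\epsilon)}$? Are $\sH(k,1+\epsilon)$ and $\sD(k,1+\epsilon)$
quasi-polynomial in $k$ for fixed $\epsilon$?
\end{question}

Our instances use $2^m$ Steiner vertices to encode $m$ bits. It would be interesting to find
much smaller ones, since the present instances leave room for sketches whose size depends
mildly on $|V|$.

\section{A Hypercube with Adjustable Cuts}
\label{sec:core}

This section describes the graph on the Steiner vertices, which is common to all our
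constructions. We write $\varphi$ and $\Phi$ for the density and the distribution function of a
standard Gaussian variable.

Fix a random vector $Z\in\R^d$, unit vectors $a_1,\dots,a_m\in\R^d$, and numbers
$c_1,\dots,c_m\ge0$. Let
\[
  Y_l\eqdef\ip{a_l}{Z},\qquad \gamma_l\eqdef\E[\varphi(Y_l)].
\]
Let $X\in\{0,1\}^m$ be a random vector whose coordinates are independent given $Z$, with
$\Pr[X_l=1\mid Z]=\Phi(Y_l)$.

\begin{definition}[Core]
The \emph{core} $Q$ is the hypercube graph on $\{0,1\}^m$, in which the edge $\{x,x'\}$ between
two vertices that differ in coordinate $l$ has weight
$c_l\cdot\E\big[\varphi(Y_l)\,\one_{\{X\in\{x,x'\}\}}\big]$.
\end{definition}

For $U\subseteq\{0,1\}^m$, let $D_lU(x)\in\{-1,0,1\}$ be the value of $\one_U$ at $x$ with
coordinate $l$ set to $1$, minus its value at $x$ with coordinate $l$ set to $0$. By definition,
\begin{equation}
  \label{eq:core-cut}
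  \cut_Q(U)=\sum_{l=1}^m c_l\,\E\big[\varphi(Y_l)\,|D_lU(X)|\big].
\end{equation}

A \emph{field} is a function $h:\R^d\to\R$ with $\|h\|_1\eqdef\E|h(Z)|<\infty$. It will describe the
net supply from the terminals. The \emph{gain} of a field is
\[
  \gain(h)\eqdef\max_{U\subseteq\{0,1\}^m}\Big(\E[h(Z)\one_U(X)]-\cut_Q(U)\Big).
\]
Clearly $|\gain(h)-\gain(h')|\le\|h-h'\|_1$. We can control the gain of fields that arise from
moving mass in a single direction.

\begin{definition}[Stein Pair]
A field $h$ and a bounded function $\omega:\R^d\to\R_+$ form a \emph{Stein pair in direction $a$} if
\[
  \E[h(Z)F(Z)]=\E\big[\omega(Z)\ip{a}{\nabla F(Z)}\big]
\]
for every bounded, continuously differentiable $F:\R^d\to\R$ with bounded gradient.
\end{definition}

The next lemma is our main tool. Its bounds involve $c_j$ and none of the other scalings.

\begin{lemma}[Adjustable Cuts]
\label{lem:core}
Let $\Lambda>0$ and $0\le\eta\le1$. Suppose that $|\ip{a_i}{a_l}|\le\eta$ for all $i\ne l$, and that
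$c_l\in[\eta\Lambda,\Lambda]$ for all $l$. If $(h,\omega)$ is a Stein pair in direction $a_j$ and
$\omega\le\Lambda$, then
\[
  \E[h(Z)\Phi(Y_j)]-c_j\gamma_j\ \le\ \gain(h)\ \le\ (\Lambda-c_j)\gamma_j .
\]
If $\omega\equiv\Lambda$, then both inequalities are equalities.
\end{lemma}

\begin{proof}
For the lower bound take $U=\{x:x_j=1\}$. Then $\E[\one_U(X)\mid Z]=\Phi(Y_j)$, and
$\cut_Q(U)=c_j\gamma_j$ by~\eqref{eq:core-cut}.

For the upper bound fix any $U$, and let
\[
  F(z)\eqdef\Pr[X\in U\mid Z=z]=\sum_{x\in U}\prod_{l=1}^m p_l^{x_l}(1-p_l)^{1-x_l},
  \qquad\text{where } p_l=\Phi(\ip{a_l}{z}).
\]
The derivative of this multilinear polynomial with respect to $p_l$ is $\E[D_lU(X)\mid Z=z]$.
By the chain rule,
\[
  \nabla F(z)=\sum_{l=1}^m a_l\,\varphi(\ip{a_l}{z})\,\E[D_lU(X)\mid Z=z],
\]
which is bounded. We apply the Stein identity to $F$ and subtract~\eqref{eq:core-cut} to get
\[
  \E[h(Z)\one_U(X)]-\cut_Q(U)
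  =\sum_{l=1}^m\E\Big[\varphi(Y_l)\Big(\omega(Z)\ip{a_j}{a_l}\,D_lU(X)-c_l\,|D_lU(X)|\Big)\Big].
\]
For $l\ne j$ we have $\omega(Z)|\ip{a_j}{a_l}|\le\eta\Lambda\le c_l$, so the $l$-th term is at most $0$.
The $j$-th term is at most $(\Lambda-c_j)\gamma_j$, because $|D_jU|\le1$ and $c_j\le\Lambda$.

Finally, if $\omega\equiv\Lambda$, then the Stein identity for $F(z)=\Phi(\ip{a_j}{z})$ gives
$\E[h(Z)\Phi(Y_j)]=\Lambda\gamma_j$, and the two bounds coincide.
\end{proof}

We need two families of Stein pairs. Below, $\sgn z$ denotes the vector of signs of the
coordinates of $z$.

\begin{lemma}
\label{lem:stein}
Let $a\in\R^d$ be a unit vector.
\begin{enumerate}
\item Suppose that the coordinates of $Z$ are independent with the Laplace density $\frac12e^{-|y|}$.
Then $h(z)=\ip{a}{\sgn z}$ and $\omega\equiv1$ form a Stein pair in direction $a$. Moreover,
$\E[\varphi(\ip aZ)]\ge1/7$.
\item Suppose that $Z\sim N(0,I_d)$. Let $h_0:\R\to\R$ be bounded, odd, and non-negative on
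$[0,\infty)$, and define
\[
  \omega_0(y)\eqdef\frac1{\varphi(y)}\int_{|y|}^\infty h_0(t)\varphi(t)\,dt .
\]
Then $h(z)=h_0(\ip az)$ and $\omega(z)=\omega_0(\ip az)$ form a Stein pair in direction $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case, integration by parts in coordinate $i$ gives
$\E[\sgn(Z_i)F(Z)]=\E[\partial_iF(Z)]$. Multiply by the $i$-th entry of $a$ and sum over $i$.
Since $\E\ip aZ^2=2$, Jensen's inequality gives $\E[\varphi(\ip aZ)]\ge e^{-1}/\sqrt{2\pi}\ge1/7$.

In the second case, $\omega_0$ is non-negative, and it is bounded because $h_0$ and
$(1-\Phi(|y|))/\varphi(y)$ are bounded. As $h_0\varphi$ is odd, we have
$\omega_0(y)\varphi(y)=\int_y^\infty h_0\varphi$ for all $y\in\R$. This function has derivative
$-h_0\varphi$ almost everywhere and tends to $0$ at $\pm\infty$. Condition on the component of $Z$
orthogonal to $a$, and integrate by parts along $a$.
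\end{proof}

\subsection{From Adjustable Cuts to Space}

We say that a class of $k$-terminal networks \emph{$q$-shatters} sets $S_1,\dots,S_m\subseteq T$ if
there is a threshold $\tau$, with $1/k\le\tau<k/q$, for which the following holds. For every
$\beta\in\{0,1\}^m$, the class contains a network $G$ such that
\[
  \beta_j=0\ \Longrightarrow\ \mincut_G(S_j)\le\tau,
  \qquad\qquad
  \beta_j=1\ \Longrightarrow\ \mincut_G(S_j)>q\tau .
\]
Adding isolated terminals preserves this property, so it suffices to construct networks with at
most $k$ terminals. The next lemma is the standard lower bound for the Index problem. We include
its proof in Appendix~\ref{app:standard}.

\begin{lemma}
\label{lem:index}
If a class $q$-shatters $m$ sets, then every $q$-sketch for it uses at least $m/13$ bits.
\end{lemma}

\section{Lower Bounds for Graphs}
\label{sec:graphs}

In this section the coordinates of $Z$ are independent Laplace variables, and $\Lambda=1$.
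We build $G$ from the core by choosing a non-negative field $g_t$ for each terminal $t$, and
joining $t$ to every $x\in\{0,1\}^m$ by an edge of weight $\E[g_t(Z)\one_{\{X=x\}}]$.
For $S\subseteq T$ and $U\subseteq\{0,1\}^m$,
\[
  \cut_G(S\cup U)=\sum_{t\in S}\E\big[g_t(Z)(1-\one_U(X))\big]
  +\sum_{t\notin S}\E\big[g_t(Z)\one_U(X)\big]+\cut_Q(U).
\]
Minimizing over $U$ gives
\begin{equation}
  \label{eq:attach}
  \mincut_G(S)=\sum_{t\in S}\E[g_t(Z)]-\gain(h_S),
  \qquad\text{where } h_S\eqdef\sum_{t\in S}g_t-\sum_{t\notin S}g_t .
\end{equation}

\subsection{Prescribing the Values of Bisections}
\label{sec:bisections}

\begin{proof}[Proof of Theorem~\ref{thm:prescribe}]
Let $d=k$ and identify $T$ with the coordinates. Let $a_j$ have entry $1/\sqrt k$ on $S_j$ and
$-1/\sqrt k$ elsewhere. For $i\neq j$ we have $\ip{a_i}{a_j}=1-2|S_i\triangle S_j|/k$, which is at most
$\eta\eqdef1-2\delta$ in absolute value. Set
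\[
  g_t(z)\eqdef\frac{1+\sgn z_t}{\sqrt k},
  \qquad
  c_j\eqdef1-\frac{(1-v_j)\sqrt k}{2\gamma_j}.
\]
Since $\gamma_j\ge1/7$ and $0\le1-v_j\le\delta/(2\sqrt k)$, we have $0\le 1-c_j\le7\delta/4$.
Hence $c_j\in[\eta,1]$.

As $|S_j|=k/2$, the constant terms in $h_{S_j}$ cancel, and $h_{S_j}(z)=\ip{a_j}{\sgn z}$.
Lemmas~\ref{lem:core} and~\ref{lem:stein} give $\gain(h_{S_j})=(1-c_j)\gamma_j$. By~\eqref{eq:attach},
\[
  \mincut_G(S_j)=\frac{\sqrt k}2-(1-c_j)\gamma_j=\frac{\sqrt k}{2}\,v_j .
\]
It remains to multiply all the weights by $2/\sqrt k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $k$ is even, as replacing $k$ by $k-1$ affects only the constants.
Let $\delta=2\epsilon\sqrt k\le1/2$, and choose sets as in Theorem~\ref{thm:prescribe} greedily.
There are at least $2^k/(k+1)$ sets of size $k/2$. Each chosen set rules out at most
$2\sum_{i\le\delta k}\binom ki\le2^{1+H_2(\delta)k}$ of them, so we obtain
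\[
  m\ge\frac{2^{(1-H_2(\delta))k}}{2(k+1)} .
\]
By Theorem~\ref{thm:prescribe}, each value $\mincut_G(S_j)$ can be set independently to $1-\epsilon$
or to $1$. Since $(1+\epsilon)(1-\epsilon)<1$, graphs $(1+\epsilon)$-shatter these sets with
$\tau=1-\epsilon$, and Lemma~\ref{lem:index} applies.

For $\epsilon=k^{-3/2}$ we have $\delta=2/k$. We can then take one side of every bisection, and
$m=\frac12\binom k{k/2}=\Omega(2^k/\sqrt k)$.
\end{proof}

\subsection{Terminals that Depend on Blocks}
\label{sec:tradeoff}

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
If $\epsilon^2k\le1/100$, then Theorem~\ref{thm:main} gives the bound $2^{\Omega(k)}$, because
$H_2(1/5)<1$. Assume from now on that $\epsilon^2k>1/100$, and set
\[
  N\eqdef100,\qquad
  b\eqdef\lfloor(2000\epsilon)^{-2}\rfloor,\qquad
  p\eqdef\lfloor\log(200\epsilon^2k)\rfloor,\qquad
  d\eqdef bp .
\]
Then $b,p\ge1$ and $d=\Omega(\epsilon^{-2}\log(2+\epsilon^2k))$. By Lemma~\ref{lem:code}, there are
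$m\ge\frac12e^{d/8}$ vectors $a_j\in\{\pm1/\sqrt d\}^d$ whose pairwise inner products are at most
$\eta=1/2$ in absolute value. We split the coordinates into $b$ blocks of length $p$, and write
$z^{(i)}$ for the $i$-th block of a vector $z$.

The terminals are the triples $t=(i,\sigma,r)\in[b]\times\{\pm1\}^p\times[2N^2]$. Their number is
$2N^2b\,2^p\le k$. Define
\[
  g_{(i,\sigma,r)}(z)\eqdef\frac{1}{2N\sqrt b}\,\one_{\{\sgn z^{(i)}=\sigma\}} .
\]
For $y\in\R$, let $\rd(y)$ be obtained by clipping $y$ to $[-N,N]$ and then rounding toward zero to a
multiple of $1/N$. This function is odd. Since $|y|-N\le y^2/(4N)$, it satisfies
\begin{equation}
  \label{eq:rounding}
  |y-\rd(y)|\le\frac1N+\frac{y^2}{4N}.
\end{equation}
The set $S_j$ consists of the terminals $(i,\sigma,r)$ with
$r\le N^2+N\cdot\rd\big(\sqrt b\,\ip{a_j^{(i)}}{\sigma}\big)$. Note that the right-hand side is an
integer in $[0,2N^2]$.

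Fix $j$ and let $W_i\eqdef\sqrt b\,\ip{a_j^{(i)}}{\sgn Z^{(i)}}$. The variables $W_1,\dots,W_b$ are
independent, and each is a sum of $p$ independent random signs divided by $\sqrt p$. In particular,
they are symmetric and $\E W_i^4\le3$. By construction,
\[
  \sum_{t\in S_j}\E[g_t(Z)]=\frac{N\sqrt b}2=50\sqrt b,
  \qquad
  h_{S_j}(Z)=\frac1{\sqrt b}\sum_{i=1}^b\rd(W_i).
\]
We compare $h_{S_j}$ with the field $h(z)=\ip{a_j}{\sgn z}$, for which
$h(Z)=b^{-1/2}\sum_iW_i$. The errors $W_i-\rd(W_i)$ are independent and have mean zero.
Hence, by~\eqref{eq:rounding},
\[
  \|h_{S_j}-h\|_1\le\big(\E(W_1-\rd(W_1))^2\big)^{1/2}\le\frac{1+\sqrt3/4}N\le\frac1{50}.
\]
Now~\eqref{eq:attach} and Lemmas~\ref{lem:core} and~\ref{lem:stein} show that for all
$c_1,\dots,c_m\in[\frac12,1]$,
\[
  \big|\mincut_G(S_j)-50\sqrt b+(1-c_j)\gamma_j\big|\le\frac1{50}.
\]
Let $\tau\eqdef50\sqrt b-\frac1{20}$, and note that $1/k\le\tau<k/2$. If $c_j=\frac12$, then
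$\mincut_G(S_j)\le50\sqrt b-\frac1{14}+\frac1{50}\le\tau$. If $c_j=1$, then
$\mincut_G(S_j)\ge\tau+0.03>(1+\epsilon)\tau$, because $\epsilon\tau\le50\epsilon\sqrt b\le0.025$.
So graphs $(1+\epsilon)$-shatter $S_1,\dots,S_m$, and Lemma~\ref{lem:index} completes the proof.
\end{proof}

\section{Lower Bounds for Hypergraphs and Directed Graphs}
\label{sec:hyper-directed}

In this section $Z\sim N(0,I_d)$. For $v\in\R^d$, let
\[
  L_v(z)\eqdef e^{\ip vz-|v|^2/2}
\]
be the density of $N(v,I_d)$ relative to $N(0,I_d)$. Both constructions use the following lemma,
whose proof is deferred to Section~\ref{sec:pool}.

\begin{lemma}[A Small Pool of Fields]
\label{lem:pool}
Let $\eta,\zeta\in(0,1)$ and $0<\theta\le\sqrt d/8$. There exist
\begin{itemize}
\item non-negative fields $g_1,\dots,g_r$, where $r\le4\zeta^{-4}e^{7\theta\sqrt d}$;
\item unit vectors $a_1,\dots,a_m$ with $|\ip{a_i}{a_j}|\le\eta$ for all $i\ne j$, where
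$m\ge\frac14e^{\eta^2d/2}$; and
\item sets $R_j^+,R_j^-\subseteq[r]$ for every $j\in[m]$,
\end{itemize}
such that the sums $P_j^\pm\eqdef\sum_{u\in R_j^\pm}g_u$ satisfy
\[
  \forall j\in[m],\qquad
  \|P_j^+-L_{\theta a_j}\|_1+\|P_j^--L_{-\theta a_j}\|_1\le12\zeta .
\]
\end{lemma}

In both constructions there are terminals $s_u$ and $t_u$ for every $u\in[r]$, and we use the sets
\[
  S_j\eqdef\{s_u:u\in R_j^+\}\cup\{t_u:u\notin R_j^-\}.
\]
Thus $R_j^+$ indexes the active sources and $R_j^-$ the active sinks. The core is built on the
vectors $a_1,\dots,a_m$ of the lemma. We will also use that $\gamma_j\le1/\sqrt{2\pi}\le0.4$.

\subsection{Directed Graphs}

\begin{proof}[Proof of Theorem~\ref{thm:directed}]
Let $\alpha\eqdef1/(8q)$, and set
\[
  \theta\eqdef2\sqrt{\ln(1/\alpha)},\qquad
  \Lambda\eqdef\frac1{\varphi(2\theta)}=\frac{\sqrt{2\pi}}{\alpha^{8}},\qquad
  \eta\eqdef\alpha^9,\qquad
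  \zeta\eqdef\frac\alpha{12},\qquad
  d\eqdef\Big\lfloor\Big(\frac{\ln k}{14\theta}\Big)^2\Big\rfloor .
\]
For large $k$ we have $\theta\le\sqrt d/8$, so Lemma~\ref{lem:pool} applies. It gives
$2r=O(q^4\sqrt k)\le k$ terminals and
$m\ge\frac14\exp(\alpha^{18}d/2)=2^{\Omega(q^{-19}\log^2k)}$ sets.

To form $G$, replace each edge of the core by two opposite arcs of the same weight. For every
$u\in[r]$ and $x\in\{0,1\}^m$, add the arcs $(s_u,x)$ and $(x,t_u)$, each of weight
$\E[g_u(Z)\one_{\{X=x\}}]$. No arc enters $s_u$ and no arc leaves $t_u$, so the inactive terminals
contribute nothing, and
\[
  \cut_G(S_j\cup U)=\E\big[(1-\one_U(X))P_j^+(Z)+\one_U(X)P_j^-(Z)\big]+\cut_Q(U).
\]
Let $C(U)$ be the same expression with $L_{\pm\theta a_j}$ in place of $P_j^\pm$. Then
$|\cut_G(S_j\cup U)-C(U)|\le\alpha$ for every $U$. We take each $c_l$ to be either $\eta\Lambda$ or
$\Lambda$.

Suppose first that $c_j=\eta\Lambda$, and let $U=\{x:x_j=1\}$. Then
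$\cut_Q(U)=\eta\Lambda\gamma_j\le\alpha$. The quantity $\E[(1-\Phi(Y_j))L_{\theta a_j}(Z)]$ is the
probability that an $N(0,1)$ variable exceeds an independent $N(\theta,1)$ variable, which is
$1-\Phi(\theta/\sqrt2)\le\frac12e^{-\theta^2/4}=\alpha/2$. By symmetry,
$\E[\Phi(Y_j)L_{-\theta a_j}(Z)]\le\alpha/2$ as well. Hence $\mincut_G(S_j)\le3\alpha$.

Suppose now that $c_j=\Lambda$. Define the truncated density
$\ell(y)\eqdef e^{\theta y-\theta^2/2}\,\one_{\{|y|\le2\theta\}}$, and let
$h_0(y)\eqdef\ell(y)-\ell(-y)$ and $h(z)\eqdef h_0(\ip{a_j}z)$. Since
$L_{\pm\theta a_j}(Z)\ge\ell(\pm Y_j)$,
\[
  \min_UC(U)\ge\E[\ell(Y_j)]-\gain(h).
\]
The function $h_0$ satisfies the assumptions of Lemma~\ref{lem:stein}. The corresponding $\omega_0$
vanishes for $|y|>2\theta$. For $|y|\le2\theta$ it is at most $\E[\ell(Y_j)]/\varphi(2\theta)\le\Lambda$.
Lemma~\ref{lem:core} therefore gives $\gain(h)\le0$. In addition,
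\[
  \E[\ell(Y_j)]=\Pr\big[|N(\theta,1)|\le2\theta\big]\ge1-e^{-\theta^2/2}\ge1-\alpha .
\]
Hence $\mincut_G(S_j)\ge1-2\alpha\ge3/4$.

Since $q\cdot3\alpha=3/8$, directed graphs $q$-shatter $S_1,\dots,S_m$ with $\tau=3\alpha$.
The theorem follows by Lemma~\ref{lem:index}.
\end{proof}

\subsection{Hypergraphs}

In a hypergraph, an inactive terminal cannot be ignored. We instead place many terminals in one
hyperedge, which is charged at most once.

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
Set
\[
  \theta\eqdef300\epsilon\le1,\qquad
  \Lambda\eqdef\theta,\qquad
  \eta\eqdef\frac1{100},\qquad
  \zeta\eqdef\frac\theta{4800},\qquad
  d\eqdef\Big\lfloor\Big(\frac{\ln k}{42\theta}\Big)^2\Big\rfloor .
\]
For large $k$, Lemma~\ref{lem:pool} applies and gives $r=O(\epsilon^{-4}k^{1/6})=O(k^{29/30})$ and
$m=2^{\Omega(\epsilon^{-2}\log^2k)}$. We add two more terminals $o^+$ and $o^-$, for a total of
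$2r+2\le k$, and use the sets $S'_j\eqdef S_j\cup\{o^+\}$.

Let $A\subseteq[r]$ be a random set that, given $Z$, is independent of $X$ and contains each $u$
independently with probability $1-e^{-g_u(Z)}$. Then
$\Pr[A\cap R_j^\pm=\emptyset\mid Z]=e^{-P_j^\pm(Z)}$. The hypergraph $G$ consists of the core and,
for every $x\in\{0,1\}^m$ and $B\subseteq[r]$, the two hyperedges
\[
  \{x,o^-\}\cup\{s_u:u\in B\}
  \qquad\text{and}\qquad
  \{x,o^+\}\cup\{t_u:u\in B\},
\]
each of weight $\Pr[X=x,\ A=B]$. Consider the cut $S'_j\cup U$. The first hyperedge is uncut exactly
when $x\notin U$ and $B\cap R_j^+=\emptyset$. The second is uncut exactly when $x\in U$ and
$B\cap R_j^-=\emptyset$. Therefore,
\[
  \cut_G(S'_j\cup U)=2-\E\big[(1-\one_U(X))e^{-P_j^+(Z)}+\one_U(X)e^{-P_j^-(Z)}\big]+\cut_Q(U).
\]
As $e^{-y}$ is $1$-Lipschitz on $\R_+$, replacing $P_j^\pm$ by $L_{\pm\theta a_j}$ changes this
expression by at most $12\zeta=\theta/400$. Define
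\[
  \ell(y)\eqdef e^{\theta y-\theta^2/2},\qquad
  h_0(y)\eqdef e^{-\ell(-y)}-e^{-\ell(y)},\qquad
  \kappa\eqdef2-\E[e^{-\ell(Y_j)}]\in[1,2],
\]
and note that $\kappa$ does not depend on $j$. With $h(z)\eqdef h_0(\ip{a_j}z)$, we have shown that
\begin{equation}
  \label{eq:hyper}
  \big|\mincut_G(S'_j)-\kappa+\gain(h)\big|\le\frac\theta{400}.
\end{equation}

The function $h_0$ is bounded and odd, and
\[
  h_0'(y)=\theta\big(\ell(y)e^{-\ell(y)}+\ell(-y)e^{-\ell(-y)}\big)\in(0,\theta].
\]
Thus $0\le h_0(t)\le\theta t$ for $t\ge0$. Since $\int_{|y|}^\infty t\varphi(t)\,dt=\varphi(y)$,
the function $\omega_0$ of Lemma~\ref{lem:stein} is at most $\theta=\Lambda$.
For $y\in[0,1]$ we have $\ell(-y)\in[e^{-3/2},1]$, and hence $h_0'(y)\ge\theta/6$.
It follows that $h_0\ge\theta/6$ on $[1,\infty)$, so
\[
  \E[h_0(Y_j)\Phi(Y_j)]=\E\big[h_0(Y_j)(2\Phi(Y_j)-1)\one_{\{Y_j>0\}}\big]
  \ge\frac\theta6\,(2\Phi(1)-1)(1-\Phi(1))\ge\frac\theta{60}.
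\]

Take each $c_l$ to be either $\eta\Lambda$ or $\Lambda$, and let $\tau\eqdef\kappa-\theta/100$.
If $c_j=\eta\Lambda$, then Lemma~\ref{lem:core} gives
$\gain(h)\ge\theta/60-\theta/250\ge\theta/80$, and~\eqref{eq:hyper} yields $\mincut_G(S'_j)\le\tau$.
If $c_j=\Lambda$, then $\gain(h)\le0$, and
$\mincut_G(S'_j)\ge\tau+3\theta/400>(1+\epsilon)\tau$, because $\epsilon\tau\le2\epsilon=\theta/150$.
So hypergraphs $(1+\epsilon)$-shatter $S'_1,\dots,S'_m$, and Lemma~\ref{lem:index} applies.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:pool}}
\label{sec:pool}

We write each shifted Gaussian as a mixture of fixed Gaussians, and then sample from the mixture.

\begin{proof}[Proof of Lemma~\ref{lem:pool}]
Define $\rho,\lambda>0$ by $\rho^2=\theta/\sqrt d\le1/8$ and $\lambda^2=\theta\sqrt d$. Then
$\rho\lambda=\theta$ and $\rho^2d=\lambda^2$. For $w\in\R^d$, let $M_w$ be the density of
$N(\rho w,(1-\rho^2)I_d)$ relative to $N(0,I_d)$. We have $\|M_w\|_1=1$, and a Gaussian integral
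in each coordinate gives
\[
  \E[M_w(Z)^2]=(1-\rho^4)^{-d/2}\exp\Big(\frac{\rho^2|w|^2}{1+\rho^2}\Big).
\]

Fix a unit vector $a$, and let $W\sim N(0,I_d)$ be independent of $Z$. If $w$ is drawn from
$N(\lambda a,I_d)$, then the mixture of the distributions $N(\rho w,(1-\rho^2)I_d)$ is
$N(\theta a,I_d)$. In terms of densities,
\[
  \E_W\big[L_{\lambda a}(W)M_W(z)\big]=L_{\theta a}(z).
\]
We next bound the second moment. We have $\E[L_{\lambda a}(W)^4]=e^{6\lambda^2}$ and
$\E[e^{2\rho^2|W|^2}]=(1-4\rho^2)^{-d/2}$. By the Cauchy--Schwarz inequality, and since
$1/(1-y)\le e^{2y}$ for $y\in[0,\frac12]$,
\[
  \E\big[L_{\lambda a}(W)^2M_W(Z)^2\big]
  \le(1-\rho^4)^{-d/2}\,e^{3\lambda^2}\,(1-4\rho^2)^{-d/4}
  \le e^{3\lambda^2+3\rho^2d}=e^{6\lambda^2}.
\]
Let $W_1,\dots,W_n$ be independent copies of $W$, where $n\eqdef\lceil\zeta^{-2}e^{6\lambda^2}\rceil$.
Bounding the first absolute moment by the standard deviation, we get
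\begin{equation}
  \label{eq:sample}
  \E_{W_1,\dots,W_n}\Big\|\frac1n\sum_{i=1}^nL_{\lambda a}(W_i)M_{W_i}-L_{\theta a}\Big\|_1\le\zeta .
\end{equation}

It remains to turn the coefficients into a choice of a subset. Let
$K\eqdef\lceil\zeta^{-2}e^{\lambda^2}\rceil$. The pool consists of the fields
$g_{(i,e)}\eqdef\frac\zeta nM_{W_i}$ for $(i,e)\in[n]\times[K]$. It does not depend on $a$, and its
size is $nK\le4\zeta^{-4}e^{7\lambda^2}$. Let $R(a)$ be the set of pairs $(i,e)$ for which $\zeta\cdot e$
is at most $L_{\lambda a}(W_i)$. Summing the fields indexed by $R(a)$ amounts to replacing each
coefficient $y=L_{\lambda a}(W_i)$ in~\eqref{eq:sample} by $\zeta\min\{\lfloor y/\zeta\rfloor,K\}$.
This changes the coefficient by at most $\zeta+y^2/(\zeta K)$, whose expectation is at most $2\zeta$
because $\E[L_{\lambda a}(W)^2]=e^{\lambda^2}$. Altogether,
\[
  \E_{W_1,\dots,W_n}\Big\|\sum_{u\in R(a)}g_u-L_{\theta a}\Big\|_1\le3\zeta .
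\]

Take at least $\frac12e^{\eta^2d/2}$ vectors $a_j$ from Lemma~\ref{lem:code}, and let
$R_j^\pm\eqdef R(\pm a_j)$. By Markov's inequality, each $j$ satisfies the required bound of $12\zeta$
with probability at least $1/2$. Hence for some outcome of $W_1,\dots,W_n$, at least half of the
indices $j$ satisfy it. We fix this outcome and discard the other indices.
\end{proof}

\section{Lower Bounds for Sparsifiers and Splitting Functions}
\label{sec:consequences}

Both corollaries are proved by converting the representation into a sketch. We may assume that
$\epsilon\ge1/k$, since increasing $\epsilon$ to $1/k$ preserves the hypotheses.

\begin{proof}[Proof of Corollary~\ref{cor:sparsifiers}]
Suppose that every network has a sparsifier of quality $q$ with at most $M$ edges or arcs.
Delete its isolated Steiner vertices and lower every weight above $k$ to $k$. Neither step changes
the clipped values. Next, round every weight up to a multiple of $\epsilon/(kM)$. This adds at most
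$\epsilon/k$ to each cut, and so increases each clipped value by a factor of at most $1+\epsilon$.
The result is a $q(1+\epsilon)$-sketch with $O(M\log(Mk))$ bits.

For graphs, $q=1+\epsilon$ and thus $M\log(Mk)=\Omega(\sG(k,1+3\epsilon))$. We now apply
Theorems~\ref{thm:main} and~\ref{thm:tradeoff}. For directed graphs, we round with $\epsilon=1$ and
apply Theorem~\ref{thm:directed} with factor $2q$.
\end{proof}

For the second corollary we use the following result.

\begin{theorem}[Kenneth and Krauthgamer~\cite{KK24}]
\label{thm:KK}
Let $F$ be a finite sum of non-negative submodular functions on $k$ elements that vanish on
$\emptyset$, and let $\epsilon\in(0,1)$. Then some non-negative combination $F'$ of
$O(\epsilon^{-2}k^3)$ of these functions satisfies $(1-\epsilon)F\le F'\le(1+\epsilon)F$.
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor:simple}]
We may assume that $\epsilon\le1/10$. Given $G$, apply Theorem~\ref{thm:KK} to the combination $F$
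and divide the result by $1-\epsilon$. We obtain a sum of at most $M=O(\epsilon^{-2}k^3)$ non-zero terms
$w\cdot g$, with $g\in\mathcal G$, that lies between $\mincut_G$ and
$\frac{(1+\epsilon)^2}{1-\epsilon}\mincut_G$.

To encode a coefficient $w$, let $\delta\eqdef\epsilon/(kM)$. Consider the candidates $i\delta/g(S)$,
where $S$ ranges over the sets with $g(S)>0$ and $i$ over the integers in $[0,\lceil k/\delta\rceil]$.
Replace $w$ by the smallest candidate that is at least $w$, or by the largest candidate if there is
none. For every $S$, if $wg(S)\le k$ then this term increases by an amount in $[0,\delta]$, and
otherwise it remains at least $k$. Thus each clipped value of the sum changes by a factor in
$[1,1+\epsilon]$.

A candidate is specified by $O(k)$ bits, and $(1+\epsilon)^3/(1-\epsilon)\le1+5\epsilon$. Therefore
\[
  \sG(k,1+5\epsilon)\le M\cdot\big(\log|\mathcal G|+O(k)\big),
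\]
and the corollary follows from Theorems~\ref{thm:main} and~\ref{thm:tradeoff}.
\end{proof}

\appendix

\section{Two Standard Facts}
\label{app:standard}

\begin{proof}[Proof of Lemma~\ref{lem:index}]
Choose $\beta\in\{0,1\}^m$ uniformly at random. Let $\Sigma$ be the $s$-bit sketch of the
corresponding network, and let $\Pi$ be the shared randomness. Since $1/k\le\tau<k/q$, the clipped value
of $S_j$ is at most $\tau$ if $\beta_j=0$ and exceeds $q\tau$ if $\beta_j=1$. Comparing the output of the
decoder with $q\tau$ therefore recovers $\beta_j$ with probability at least $2/3$. By the independence of
the bits and Fano's inequality,
\[
  s\ge I(\beta;\Sigma\mid\Pi)\ge\sum_{j=1}^mI(\beta_j;\Sigma\mid\Pi)\ge m\big(1-H_2(1/3)\big)\ge m/13 .
  \qedhere
\]
\end{proof}

\begin{lemma}[Nearly Orthogonal Vectors]
\label{lem:code}
For every $d\ge1$ and $\eta\in(0,1)$, there are at least $\frac12e^{\eta^2d/2}$ vectors in
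$\{\pm1/\sqrt d\}^d$ whose pairwise inner products are at most $\eta$ in absolute value.
\end{lemma}

\begin{proof}
Take a maximal family with this property. Every $x\in\{\pm1/\sqrt d\}^d$ satisfies $|\ip xa|>\eta$ for
some member $a$. By Hoeffding's inequality, each member accounts for at most a $2e^{-\eta^2d/2}$
fraction of the vectors $x$.
\end{proof}

\end{document}
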